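# The zero sets of the Bergman spaces: an exact Korenblum criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give explicit necessary and sufficient conditions for a sequence to be a zero set of the Bergman space $A^p$ or of the growth space $A^{-\alpha}$. As in Korenblum's theory, they compare partial Blaschke sums with entropies attached to finite subsets of the circle. They hold for arbitrary sequences, including those of critical density. As an application, we answer a question of Borichev and Lyubarskii on the decay of functions along uniqueness sets.

## 1. Introduction

For $0<p<\infty$ and $\gamma>-1$, the space $A^p_\gamma$ consists of the analytic functions in $\mathbb D$ with
$$\|f\|_{p,\gamma}^p=\int_{\mathbb D}|f|^p(1-|z|)^\gamma\,dA<\infty .$$
We write $A^p=A^p_0$. The space $A^{-\alpha}$, $\alpha>0$, is defined by $|f(z)|\le C_f(1-|z|)^{-\alpha}$.

Throughout, $Z$ is a sequence in $\mathbb D\setminus\{0\}$, with repetitions allowed and no limit point in $\mathbb D$. Zeros at the origin can always be divided out.

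### Previous results

For a nonempty finite set $F\subset\mathbb T$ with complementary arcs $I$, put
$$\kappa(F)=\sum_I\frac{|I|}{2\pi}\log\frac{2\pi e}{|I|}.$$
The *star* of $F$ is the union of the Stolz angles with vertices in $F$. Let $\Sigma_Z(F)$ be the sum of $1-|a|$ over the points $a\in Z$ in this star.

Korenblum [Ko] proved that the zero sets of $\bigcup_\alpha A^{-\alpha}$ are characterized by $\Sigma_Z(F)=O(\kappa(F))$. The best geometric results for an individual space are due to Seip [S1, S2]; see [HKZ, Ch. 4].

- For $A^{-\alpha}$, the condition $\Sigma_Z(F)\le\alpha\kappa(F)+C$ is sufficient. The same condition with an additional term $O(\log\kappa(F))$ is necessary.
- For $A^p$, it is sufficient that $\limsup_{\kappa(F)\to\infty}\Sigma_Z(F)/\kappa(F)$ be less than $1/p$, and necessary that it be at most $1/p$.

Exact criteria are known, but they are implicit. Luecking's [Lu] asks for the existence of a suitable harmonic function. Khabibullin's criterion for $A^{-\alpha}$ [Kh] tests $Z$ against all Jensen potentials, or against the Green functions of all domains that are finite unions of discs. Hou and Ma [HM] recently gave a dual criterion, involving relative entropy, for the Fock space. A complete geometric description of Bergman zero sets has remained open; see [BL], [Pe], [KR].

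### New results

Write $z=e^{ix-y}$, so that $y=\log(1/|z|)$. Put $d\lambda=dx\,dy/2\pi$ on $[0,2\pi)\times(0,\infty)$. For a finite set $F$, let $\ell_F$ be the step function equal to $|I|$ on each complementary arc $I$, and let $U_F$ be its Poisson integral. Define
$$\chi_F=\frac{y}{y+U_F}.$$
This elementary function is a soft version of the indicator of the star. Along every radius it falls from $1$ at the origin to $0$ at the circle. For such a cut-off $\chi$ we write
$$\chi'=\frac{\partial\chi}{\partial y},\qquad N_Z(\chi)=\sum_{a\in Z}\chi(a)\log\frac1{|a|}.$$

Call $F$ *dyadic* if it is the set of endpoints of a finite partition of $[0,2\pi)$ into dyadic intervals. Call a real $\phi\in C^2(\mathbb D\setminus\{0\})$ a *regular weight*, with constant $A$, if
$$y|\nabla\phi|+y^2|\Delta\phi|\le A,$$
the derivatives being taken in $(x,y)$. Let $A(\phi)$ be the space of analytic functions in $\mathbb D$ with $\|f\|_\phi=\sup_{y\le1}|f|e^{-\phi}<\infty$.

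**Theorem 1.** *Let $\phi$ be a regular weight. Then $Z$ is a zero set for $A(\phi)$ if and only if*
$$K:=\sup_F\Big[N_Z(\chi_F)-\int\phi\,\chi_F'\,d\lambda\Big]<\infty .$$
*More precisely, with $C$ depending only on $A$:*

1. *If $f$ vanishes on $Z$ and $\|f\|_\phi\le1$, then $|f(0)|\le Ce^{-K}$.*
2. *If $K<\infty$, there is $f$ with zero sequence exactly $Z$, $\|f\|_\phi\le1$ and $|f(0)|\ge e^{-K}/C$.*

*The same holds if the supremum is restricted to dyadic $F$.*

In particular, **$Z$ is a zero set for $A^{-\alpha}$ if and only if there is $C$ such that, for all finite $F\subset\mathbb T$,**
$$\sum_{a\in Z}\frac{(1-|a|)^2}{1-|a|+U_F(a)}\ \le\ \frac{\alpha}{2\pi}\int_{\mathbb D}\frac{dA(z)}{1-|z|+U_F(z)}+C. \tag{1}$$

For the Bergman spaces, one averages over finitely many sets $F$ and uses the entropy of the density $\chi'$.

**Theorem 2.** *Let $\mathcal C$ be the set of finite convex combinations of the functions $\chi_F$. Then $Z$ is a zero set for $A^p_\gamma$ if and only if*
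$$K:=\sup_{\chi\in\mathcal C}\Big[N_Z(\chi)-\frac1p\int\chi'\log\frac{\chi'}{y^{\gamma}}\,d\lambda\Big]<\infty. \tag{2}$$
*Assertions 1 and 2 of Theorem 1 hold for $\|f\|_{p,\gamma}$, with $C=C(p,\gamma)$. Dyadic sets again suffice.*

Kraus [Kr] proved that the critical sets of nonconstant bounded analytic functions are exactly the zero sets of $A^2_1$. So (2), with $p=2$ and $\gamma=1$, also characterizes these critical sets.

Next, let $\mathcal A^r_s$ be the space defined by $\log|f(z)|\le r\log^s\frac1{1-|z|}+C_f$. A non-decreasing function $M:[0,1)\to(0,\infty)$ is a *minorant* for a space $X$ if the following holds: whenever $E$ is a hyperbolically separated uniqueness set for $X$, and $f\in X$ satisfies $\log|f(a)|\le-M(|a|)$ on $E$, we have $f=0$.

For $H^\infty$ [LS], and for the unions $\bigcup_r\mathcal A^r_s$ with $s<1$ [BL], the minorants are characterized by $\int_0\frac{du}{uM(1-u)}<\infty$. Borichev and Lyubarskii [BL, §1] asked for the answer in the Bergman space and in the individual spaces $\mathcal A_s^r$, $0<s<1$. It turns out to be different.

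**Theorem 3.** *Let $X=\mathcal A^r_s$ with $r>0$ and $0<s\le1$, or let $X=A^p_\gamma$ and $s=1$. Then $M$ is a minorant for $X$ if and only if*
$$\int_0\Big(\log\frac1u\Big)^{s}\frac{du}{u\,M(1-u)}<\infty. \tag{3}$$

In Section 6 we also find the sharp logarithmic term in the classical necessary condition.

The proof of Theorem 1 rests on two facts. First, $y\chi_F$ is subharmonic, so it yields a Jensen formula without error term. Second, a stopping time applied to the contact set of an obstacle problem produces a set $F$ for which this formula loses only a bounded amount. The use of Jensen potentials follows [Kh]. The final averaging step comes from Horowitz [Ho] and Luecking [Lu].

## 2. The test functions

We identify functions on $\mathbb D\setminus\{0\}$ with $2\pi$-periodic functions of $\zeta=x+iy$ in the upper half-plane $\mathbb H$. The symbol $u(0)$ means the value at the centre of the disc. The Riesz measure of a smooth function $u$ is $\Delta u\,d\lambda$.

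Let $\ell$ be measurable and periodic, with $0<\inf\ell\le\sup\ell\le2\pi$, and let $U$ be its Poisson integral. Put
$$S=\frac Uy=\frac1\pi\int_{\mathbb R}\frac{\ell(t)\,dt}{|\zeta-t|^2},\qquad \chi=\frac1{1+S},\qquad V=y\chi,\qquad \omega=\Delta V .$$

**Lemma 1.**

(a) *We have $\chi'>0$ and $\int_0^\infty\chi'\,dy=1$ for each $x$. Moreover,*
$$|\nabla\chi|\le \frac{2U}{(y+U)^2}\le\min\Big(\frac1{2y},\frac{4\pi}{y^2}\Big),\qquad |\nabla V|\le2 .$$
*Also $\chi'\asymp(1+y)^{-2}$, with constants depending on $\ell$.*

(b) *$|\nabla^k\chi'|\le C_ky^{-k}\chi'$, with absolute constants $C_k$.*

(c) *$0\le\omega\le4\chi'$ and $\int\omega\,d\lambda=1$.*

(d) *Let $u\in L^1(\mathbb D)$ be subharmonic with Riesz measure $\mu$, and finite and continuous near $0$. Then*
$$\int u\,\omega\,d\lambda=u(0)+\int V\,d\mu. \tag{4}$$

*Proof.* We have $\nabla\chi=-\nabla S/(1+S)^2$ and
$$-S_y=\frac{2y}\pi\int\frac{\ell(t)\,dt}{|\zeta-t|^4},\qquad |\nabla S|\le\frac2\pi\int\frac{\ell(t)\,dt}{|\zeta-t|^3}\le\frac{2S}y. \tag{5}$$
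This gives (a).

The estimates $|\nabla^kg|\le C_ky^{-k}g$ hold for $g=1$, $g=y$ and $g=|\zeta-t|^{-2}$. They are preserved by positive linear combinations, products and reciprocals. This gives (b).

Since $yS$ is harmonic, $y\Delta S+2S_y=0$. Hence
$$\omega=\frac{2y|\nabla S|^2}{(1+S)^3}. \tag{6}$$
By (5) and Cauchy–Schwarz, $y|\nabla S|^2\le2S|S_y|$. Thus $0\le\omega\le4\chi'$.

Extend $V$ by zero outside $\mathbb D$. The extension is $C^1$ across $\mathbb T$, because $V=O(y^2)$ and $\nabla V=O(y)$. Near the origin, $V+\log|z|=-yU/(y+U)$ is bounded. So $V+\log|z|$ extends to a subharmonic function on $\mathbb C$ with Riesz measure $\omega\,d\lambda$, equal to $\log|z|$ outside $\mathbb D$. Consequently $\int\omega\,d\lambda=1$ and
$$\int\log|z-a|\,\omega(z)\,d\lambda(z)=\log|a|+V(a),\qquad a\ne0 .$$
Expanding for large $a$ shows that $\int z^k\omega\,d\lambda=0$ for $k\ge1$. The Riesz decomposition now gives (4) when $u$ is subharmonic near $\overline{\mathbb D}$.

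In general, apply this to $u(Rz)$ and let $R\uparrow1$. On the left, dilation is continuous in $L^1$, and $\omega\,d\lambda$ has bounded density away from the origin. On the right, $V(a/R)$ increases to $V(a)$. ∎

For an interval $I$ put
$$Q_I=I\times(0,|I|],\qquad T_I=I\times(|I|/2,|I|].$$
Intervals are half-open. The boxes $T_J$, with $J\subset[0,2\pi)$ dyadic, partition the region $0<y\le2\pi$.

**Lemma 2.** *Let $\ell=\ell_F$. Let $I$ run over the complementary intervals of the periodic lift of $F$, and choose points $\zeta_I\in T_I$ periodically. With absolute constants:*

(a) *$\displaystyle\omega(\zeta)\le C\sum_I\frac{|I|^3}{|\zeta-\bar\zeta_I|^4}$, and $V\le 4y^2/|I|$ on $Q_I$.*

(b) *$\int|\nabla\chi|\,d\lambda\le C$ and $\sum_{J\text{ dyadic}}|J|\operatorname{osc}_{T_J}\chi\le C$.*

(c) *For every regular weight $\phi$, $\ \big|\int\phi\,\omega\,d\lambda-\int\phi\,\chi'\,d\lambda\big|\le CA$.*

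*Proof.* We first show that, for $k=2,3$,
$$\frac{|I|^{k-1}}{(1+S)^k}\int_I\frac{dt}{|\zeta-t|^{k+1}}\le\frac{C|I|^k}{|\zeta-\bar\zeta_I|^{k+1}}. \tag{7}$$
Let $d=\operatorname{dist}(\zeta,I)$, so that $|\zeta-\bar\zeta_I|\le d+2|I|$. If $d\ge|I|$, then (7) is immediate. If $d<|I|$, the integral is at most $Cd^{-k}$, while $S\ge |I|/(4\pi d)$. The left side is then at most $C/|I|$, which proves (7).

A second application of Cauchy–Schwarz in (5) gives
$$y|\nabla S|^2\le\frac4\pi\int\frac{\ell(t)^2\,dt}{|\zeta-t|^4}.$$
Together with (6), and (7) for $k=3$, this proves the bound for $\omega$. On $Q_I$ the harmonic measure of $I$ is at least $1/4$, so $U\ge|I|/4$. This proves (a).

By (5), and (7) for $k=2$,
$$|\nabla\chi|\le C\sum_I\frac{|I|^2}{|\zeta-\bar\zeta_I|^3}.$$
Each term has integral $O(|I|)$ over $\mathbb H$, so the sum has bounded integral over one period. The values of the sum on any box $T_J$ are comparable to each other. This gives (b).

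Finally, $\omega-\chi'=\operatorname{div}(y\nabla\chi)$ and $\phi=O(1+|\log y|)$. By Lemma 1(a), integration by parts produces no boundary terms:
$$\int\phi\,(\omega-\chi')\,d\lambda=-\int y\,\nabla\phi\cdot\nabla\chi\,d\lambda. \tag{8}$$
So (c) follows from (b). ∎

## 3. Proof of Theorem 1

Constants in this section depend only on $A$. We write $V_F,\omega_F$ for the functions associated with $\ell_F$.

**Normalization.** Let $c$ be the value of $\phi$ at $\zeta=i$. For $y\ge1$ we have $|\phi-c|\le C(1+\log y)$. Using a cut-off in $1\le y\le2$, modify $\phi$ so that
$$\phi=c-|z|^2\qquad\text{for } y\ge2 .$$
The norm is unchanged. The number $K$ changes by $O(1)$, since $\chi_F'\le4\pi/y^2$. The new weight is regular, with a controlled constant that we again call $A$. It belongs to $C^2(\mathbb D)$ and satisfies $(1-|z|)|\nabla_z\phi|\le C$.

**Necessity.** Suppose that $f$ vanishes on $Z$, $f(0)\neq0$ and $\|f\|_\phi\le1$. By the maximum principle, $\log|f|\le\phi+C$ in all of $\mathbb D$. In particular $\log|f|\in L^1(\mathbb D)$. By (4) and Lemma 2(c),
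$$\log|f(0)|+N_Z(\chi_F)\le\int\log|f|\,\omega_F\,d\lambda\le\int\phi\,\chi_F'\,d\lambda+C .$$
This is assertion 1.

**Sufficiency.** Now let $K<\infty$ be the supremum over dyadic sets.

*Step 1: an obstacle problem.* Fix $n\ge1$. Let $B$ be the Blaschke product of the first $n$ points of $Z$, or of all of them if there are fewer. Fix a smooth convex function $\sigma$ that vanishes on $(-\infty,0]$ and has slope $1$ on $[1,\infty)$. Put
$$\phi_n=\phi+(A+1)\,\sigma\big(\log(1/y)-n\big),\qquad u=\log|B|-\phi_n .$$
Then $\phi_n\ge\phi$, with equality for $y\ge e^{-n}$. The weights $\phi_n$ are regular with a common constant $A'$, and $\Delta\phi_n\ge y^{-2}$ for small $y$.

The function $u$ has a superharmonic majorant that equals $u$ near $\mathbb T$. Indeed, let $G=-\log|B|+L(1-|z|^2)\ge0$, with $L$ so large that $u+G$ is superharmonic in $\mathbb D$. Let $\eta$ be a smooth increasing function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Since $G$ is smooth near $\mathbb T$ and vanishes there, $\Delta(\eta(y/\delta)G)=O(1/\delta)$ on $y<3\delta$. There $\Delta u\le-y^{-2}$. So $u+\eta(y/\delta)G$ is the required majorant when $\delta$ is small.

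Let $v$ be the least superharmonic majorant of $u$. It exists because the lower regularization of the infimum of all superharmonic majorants is superharmonic, and majorizes $u$ by continuity. Put
$$w=v-u\ge0,\qquad \mathcal E=\{w=0\}.$$
The set $\mathcal E$ is relatively closed and contains $\{y\le\delta\}$. By Poisson modification, $v$ is harmonic off $\mathcal E$. So the Riesz measure $\nu$ of $-v$ is carried by $\mathcal E$.

In the disc $|z|<e^{-2}$ the function $w$ is nonnegative and strictly superharmonic, hence positive. Thus $\mathcal E\subset\{y\le2\}$.

*Step 2: an estimate at contact points.* Lift $w$ and $\nu$ to $\mathbb H$. We claim that, for $\zeta_0=x_0+iy_0\in\mathcal E$,
$$\int_{\mathbb H}\frac{y_0^2\,w(\zeta)}{|\zeta-\bar\zeta_0|^4}\,dx\,dy+\int_{\mathbb H}\frac{y_0^2\,y^2}{|\zeta-\bar\zeta_0|^4}\,d\nu(\zeta)\le C. \tag{9}$$

Use the variable $\xi=(\zeta-\zeta_0)/(\zeta-\bar\zeta_0)\in\mathbb D$. Since $\Delta\phi_n\le A'/y^2$, the function $w+A'\log(1-|\xi|^2)$ is superharmonic, and its negative has Riesz measure at least $\nu$. It vanishes at $\xi=0$. Jensen's formula gives
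$$\frac1{2\pi}\int_0^{2\pi}w(re^{i\theta})\,d\theta+\int\log^+\frac r{|\xi|}\,d\nu\le A'\log\frac1{1-r^2}.$$
Integrate against $2r\,dr$, and use
$$\int_0^1 2r\log^+\frac r{|\xi|}\,dr=\log\frac1{|\xi|}-\frac{1-|\xi|^2}2\ge\frac{(1-|\xi|^2)^2}4 .$$
Since $|d\xi/d\zeta|^2=4y_0^2/|\zeta-\bar\zeta_0|^4$ and $1-|\xi|^2=4yy_0/|\zeta-\bar\zeta_0|^2$, we obtain (9).

*Step 3: the choice of $F$.* Let $\mathcal P$ consist of the maximal dyadic intervals $I\subset[0,2\pi)$ for which $T_I$ meets $\mathcal E$. Since $\mathcal E\supset\{y\le\delta\}$, these intervals form a finite partition. By maximality, the boxes $Q_I$, $I\in\mathcal P$, cover $\mathcal E$.

Let $F$ be the corresponding dyadic set, and choose $\zeta_I\in T_I\cap\mathcal E$. Lemma 2(a), periodicity and (9) give
$$\int w\,\omega_F\,d\lambda\le C\sum_{I\in\mathcal P}|I|\int_{\mathbb H}\frac{|I|^2w}{|\zeta-\bar\zeta_I|^4}\,dx\,dy\le C .$$
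Since $|\zeta-\bar\zeta_I|\le3|I|$ on $Q_I$, they also give
$$\int V_F\,d\nu\le\sum_{I\in\mathcal P}\frac4{|I|}\int_{Q_I}y^2\,d\nu\le C\sum_{I\in\mathcal P}|I|\le C .$$
Apply (4) to $-v$ and to $\log|B|$. Using $\phi_n\ge\phi$ and Lemma 2(c), we get
$$\begin{aligned}v(0)&=\int(u+w)\,\omega_F\,d\lambda+\int V_F\,d\nu\\&\le\log|B(0)|+N_Z(\chi_F)-\int\phi\,\chi_F'\,d\lambda+C\\&\le\log|B(0)|+K+C.\end{aligned} \tag{10}$$

*Step 4: passing to an analytic function.* Put $b_z(\xi)=(z-\xi)/(1-\bar z\xi)$, and let
$$\mathcal Bg(z)=\frac1\pi\int_{\mathbb D}g(b_z(\xi))\,dA(\xi)$$
be the Berezin transform. It fixes integrable harmonic functions and increases subharmonic ones. Also
$$\mathcal B\Big(\log\frac1{|b_a|}\Big)(z)=\frac{1-|b_a(z)|^2}2\le\frac{1-|a|^2}2\operatorname{Re}\frac{1+\bar az}{1-\bar az}.$$
The right side is harmonic in $z$, and its value at $0$ is at most $\log(1/|a|)$.

Let $R=n/(n+1)$, and decompose $v(Rz)$ into a Poisson integral and a Green potential. The last inequality yields a harmonic function $h_n$ with
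$$\mathcal B[v(R\,\cdot)]\le h_n,\qquad h_n(0)\le v(0).$$
The functions $\phi_n(Rz)$ are uniformly Lipschitz in the hyperbolic metric, so $\mathcal B[\phi_n(R\,\cdot)]\le\phi_n(R\,\cdot)+C$. Applying $\mathcal B$ to the dilate of the inequality $\log|B|\le\phi_n+v$ gives
$$\log|B(Rz)|\le\phi_n(Rz)+h_n(z)+C .$$

Put $f_n(z)=B(Rz)e^{-h_n(z)-i\tilde h_n(z)-C}$, where $\tilde h_n$ is a harmonic conjugate. Then $|f_n(z)|\le e^{\phi_n(Rz)}$, and $|f_n(0)|\ge e^{-K-C}$ by (10). By Montel's theorem, a subsequence converges to a function $f$ with $|f|\le e^\phi$ and $|f(0)|\ge e^{-K-C}$. By Hurwitz's theorem, its zero sequence is exactly $Z$. ∎

**Derivation of (1).** Take $\phi=\alpha\log(1/y)$. Integration by parts gives
$$\int\chi'\log\frac1y\,d\lambda=\int_{y<1}\frac{d\lambda}{y+U}+O(1). \tag{11}$$
Now replace $y$ by $1-|z|=y+O(y^2)$, and $d\lambda$ by $dA/2\pi=e^{-2y}d\lambda$. Uniformly in $F$, the integral changes by $O(1)$, and the sum over $Z$ changes by $O(\sum y(a)^2)$. Either form of the condition, applied to a single $F$, forces $\sum y(a)^2<\infty$. So the two forms are equivalent.

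## 4. Proof of Theorem 2

For $\chi\in\mathcal C$ put $V=y\chi$ and $\omega=\Delta V$. By linearity, Lemma 1(b)–(d), Lemma 2(c), and the statements of Lemma 1(a) not involving $U$ remain valid. By Lemma 1(b),
$$\phi_\chi=\frac1p\log\frac{\chi'}{y^\gamma}$$
satisfies $|\nabla^k\phi_\chi|\le C_k(p,\gamma)\,y^{-k}$ for $k\ge1$. In particular, the weights $\phi_\chi$ are uniformly regular. The functional in (2) is
$$J(\chi)=N_Z(\chi)-\int\phi_\chi\,\chi'\,d\lambda .$$

**Necessity.** Let $f$ vanish on $Z$, with $\|f\|_{p,\gamma}\le1$ and $f(0)\ne0$. By (4) and Lemma 2(c),
$$\log|f(0)|+J(\chi)\le\frac1p\int\log\Big(\frac{|f|^py^\gamma}{\chi'}\Big)\,\omega\,d\lambda+C .$$
We have $\int\log(1+y)\,\omega\,d\lambda\le C$ and $\omega\le4\chi'$. By Jensen's inequality for the probability measure $\omega\,d\lambda$, the right side is at most
$$\frac1p\log\int\frac{4|f|^py^\gamma}{(1+y)^{\gamma+2}}\,d\lambda+C\le C .$$
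In the last step we used that $|f|\le C$ for $y\ge1$.

**Sufficiency.** Let $K<\infty$ be the supremum over convex combinations of the $\chi_F$ with $F$ dyadic. Let $\mathcal C_n$ be the convex hull of the finitely many such $\chi_F$ whose intervals all have length at least $2\pi2^{-n}$.

On $\mathcal C_n$ we have $\chi'\asymp(1+y)^{-2}$, with constants depending on $n$. So $J$ is continuous there and may be differentiated under the integral sign. Let $\chi_n$ maximize $J$ on $\mathcal C_n$, and write $\psi_n=\phi_{\chi_n}$.

For $\chi_F\in\mathcal C_n$, the derivative of $J$ at $\chi_n$ in the direction $\chi_F-\chi_n$ is nonpositive. Since $\int(\chi_F'-\chi_n')\,d\lambda=0$, this says that
$$N_Z(\chi_F)-\int\psi_n\,\chi_F'\,d\lambda\le J(\chi_n)\le K. \tag{12}$$

Let $c_n$ be the value of $\psi_n$ at $\zeta=i$. Then $|\psi_n-c_n|\le C(1+|\log y|)$. The numbers $c_n$ are bounded above by Lemma 1(a), and bounded below by (12) for one fixed $F$. Hence a subsequence of $\psi_n$ converges locally in $C^2$ to a regular weight $\psi$, whose constant depends only on $p$ and $\gamma$.

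By dominated convergence in (12),
$$N_Z(\chi_F)-\int\psi\,\chi_F'\,d\lambda\le K\qquad\text{for every dyadic }F .$$
Theorem 1 gives $f$ with zero sequence $Z$, such that $|f(0)|\ge e^{-K}/C$ and $|f|\le e^\psi$ for $y\le1$. Since $e^{p\psi_n}y^\gamma=\chi_n'$, Fatou's lemma gives, for every $x$,
$$\int_0^1|f|^py^\gamma\,dy\le\int_0^\infty e^{p\psi}y^\gamma\,dy\le1 .$$
Integral means increase with the radius, so $\|f\|_{p,\gamma}\le C$. ∎

## 5. Proof of Theorem 3

Constants may now depend on all the data. Put $t=\log(1/y)$ and write $M(|z|)=m(t)$. Condition (3) is equivalent to $\int^\infty t^s\,dt/m(t)<\infty$.

For $X=A^p_\gamma$ put $r=(1+\gamma)/p$. In all cases, a nonzero $f\in X$ satisfies, for $t\ge2$,
$$\log|f|\le Ct^s,\qquad \frac1{2\pi}\int_0^{2\pi}\log|f|\,dx\le rt^s+C .$$
For $A^p_\gamma$ the second bound follows from $\int|f|^p\,dx\le Cy^{-1-\gamma}$. Let $Z(f)$ be the sequence of zeros of $f$ other than the origin. Jensen's formula gives
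$$\sum_{b\in Z(f)}(y(b)-y)^+\le rt^s+C,\qquad \int_0^{2\pi}\log^-|f|\,dx\le Ct^s. \tag{13}$$
Note also that $\mathcal A^r_s=A(\phi)$ for the regular weight $\phi=r\log^s(e+1/y)$.

### 5.1. Condition (3) is sufficient

Assume (3). By monotonicity, $\sum n^s/m(n)<\infty$ and $m(n)\ge cn^{1+s}$. Let $f\in X$ be nonzero, with $\log|f|\le-M$ on a separated set $E$. We show that $E$ is not a uniqueness set. Finitely many points may be ignored, so assume that $t\ge2$ on $E$.

Choose $0<\delta<1/2$ such that the discs $D_a=\{|\zeta-a|<\delta y(a)\}$, $a\in E$, are disjoint. Let $E_n=\{a\in E:n\le t(a)<n+1\}$. By separation, $\sum_{E_n}y(a)\le C$.

Put $a\in E_n$ in the set $E'$ if $f$ has a zero $b(a)$ within distance $\delta y(a)/n^2$ of $a$. Let $E''=E\setminus E'$.

For $a\in E''\cap E_n$, let $k_a$ be the number of zeros of $f$ in $D_a$. Jensen's formula in $D_a$ gives
$$m(n)\le2k_a\log n+\frac1{|D_a|}\int_{D_a}\log^-|f|\,dx\,dy .$$
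Multiply by $y(a)/m(n)$, sum, and use (13):
$$\sum_{E''\cap E_n}y(a)\le \frac{C\,(\beta_n\log n+n^s)}{m(n)},\qquad \beta_n=\sum_{b\in Z(f),\ |t(b)-n|\le2}y(b).$$
By (13), $\sum_{n\le N}\beta_n\le CN^s$. Summing over dyadic blocks of $n$ therefore gives $\sum_{E''}y(a)<\infty$.

The zeros $b(a)$, $a\in E'$, are distinct, and $\sum_{E'}|a-b(a)|\le C\sum n^{-2}$. Since $V\le y$ and $|\nabla V|\le2$, we obtain
$$N_E(\chi)\le N_{Z(f)}(\chi)+C\qquad\text{for all }\chi\in\mathcal C .$$
By Theorem 1 or Theorem 2, $E$ is a zero set for $X$.

### 5.2. An atomization lemma

Seip [S2] proved a result of the following kind when $\Delta\Psi\asymp y^{-2}$ near $\mathbb T$. Theorem 1 lets us dispense with the lower bound.

**Lemma 3.** *Let $\Psi\in C^2(\mathbb D)$ be a regular weight that is subharmonic near $\mathbb T$. There is $f_0\ne0$ with $\|f_0\|_\Psi\le1$ whose zeros form a separated set $Z$, lying on the circles $y=2\pi2^{-k}$, such that*
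$$\sum_{a\in Z}(y(a)-y_0)^+=\frac1{2\pi}\int_0^{2\pi}\Psi(x+iy_0)\,dx+O(1),\qquad 0<y_0\le1 .$$

*Proof.* For all sufficiently short dyadic intervals $I$, put
$$\mu_I=\frac1{|I|}\int_{T_I}y\,\Delta\Psi\,d\lambda\in[0,C].$$
For the remaining ones put $\mu_I=0$. The integers
$$n_I=\Big\lfloor\sum_{J\supseteq I}\mu_J\Big\rfloor-\Big\lfloor\sum_{J\supsetneq I}\mu_J\Big\rfloor$$
are nonnegative and bounded. Form $Z$ by placing $n_I$ points at height $|I|$, above the midpoints of $n_I$ equal subintervals of $I$.

Let $\chi$ be $\chi_F$ or $(1-y_0/y)^+$. In both cases $0\le\chi\le1$, $\chi$ increases with $y$, and $\sum|I|\operatorname{osc}_{T_I}\chi\le C$. Hence
$$N_Z(\chi)-\int y\chi\,\Delta\Psi\,d\lambda=\int_0^{2\pi}\sum_{I\ni x}(n_I-\mu_I)\,\chi(x+i|I|)\,dx+O(1).$$
Along each dyadic chain, the partial sums of $n_I-\mu_I$ lie in $(-1,0]$. By Abel summation, the right side is $O(1)$.

For $\chi=\chi_F$, apply (4) to the subharmonic functions $\Psi+L|z|^2$ and $L|z|^2$, with $L$ large. With Lemma 2(c), this gives $N_Z(\chi_F)=\int\Psi\chi_F'\,d\lambda+O(1)$. Theorem 1 now provides $f_0$. For $\chi=(1-y_0/y)^+$, the ordinary Jensen formula gives the stated identity. ∎

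### 5.3. Condition (3) is necessary

Suppose that (3) fails. We construct $f\in X$ that is very small on a non-Blaschke set, and whose zeros nearly exhaust the bound (13) along a sequence of circles.

For $t\ge2$ let $\phi=rt^s$. Direct computation gives
$$|\nabla\phi|/y+|\nabla\phi|^2\le C\Delta\phi\le C/y^2. \tag{14}$$
Below we choose numbers $\tau_j\uparrow\infty$, $j\ge1$. Let $g$ be the convolution of $\tau\mapsto\min_j(j+|\tau-\tau_j|)$ with a fixed smooth probability density on $[-1,1]$. Its first two derivatives are bounded independently of the $\tau_j$. So by (14) we can fix $\varepsilon\in(0,1)$ in advance such that
$$\Delta\big(\phi-\varepsilon g(\phi)\big)\ge\tfrac12\Delta\phi .$$

*Building blocks.* Let $T$ run over large powers of $2$, and put
$$\delta_T=\frac{c_2T^s}{m(4T)+T^s},\qquad N_T=\lceil e^T\rceil ,$$
with a small constant $c_2$ chosen below. Since (3) fails, $\sum T\delta_T=\infty$. This remains true after discarding those $T$ with $\delta_T<T^{-2}$, which we do.

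Let $q_T$ be a positive harmonic function, smooth on $\overline{\mathbb D}$, with $q_T(0)=1$ and $q_T\ge1/(2\delta_T)$ on an arc of length $2\pi\delta_T$. Put
$$h_T(z)=c_1T^s\big(1-q_T(z^{N_T})\big).$$
Then $h_T(0)=0$ and $h_T\le c_1T^s$. For $t\le T/2$, Harnack's inequality gives $|h_T|\le4c_1T^s\exp(-e^{T/2})$. So we can fix $c_1$, independently of $c_2$, such that
$$\sum_Th_T^+\le\varepsilon\phi/4\qquad(t\ge2). \tag{15}$$

Let $E_T$ be the set of centres of the dyadic boxes $T_I$ at which $2T\le t\le4T$ and $q_T(z^{N_T})\ge1/(4\delta_T)$. In this range $N_Ty\le2e^{-T}=o(\delta_T)$. So, for large $T$, the last inequality holds whenever $e^{iN_Tx}$ lies in the middle half of the arc. These $x$ fill $N_T$ intervals of length $\pi\delta_T/N_T$, which is much larger than $y$. Each of the $\asymp T$ dyadic generations therefore contributes at least $c\delta_T$ to $\sum y(a)$, and
$$\sum_{a\in E_T}y(a)\ge cT\delta_T .$$
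If $c_2$ is small enough, then also
$$h_T\le-m(4T)-2\phi\qquad\text{on }E_T. \tag{16}$$

*The induction.* Start with a large $\tau_1$. Given $\tau_j$, choose a finite set $\mathcal T_j$ of values of $T$, larger than all those used before, such that $H_j=\sum_{T\in\mathcal T_j}h_T$ and $E^{(j)}=\bigcup_{T\in\mathcal T_j}E_T$ satisfy
$$|H_j|\le2^{-j}\ \text{ inside the circle }\phi=2\tau_j,\qquad \sum_{a\in E^{(j)}}y(a)\ge j^2 .$$
With $\eta$ as in Section 3, put $R_j=\eta(\phi/b_j)H_j$. Take $b_j\ge2\tau_j$ so large that $\phi\le b_j$ on $E^{(j)}$ and
$$|\Delta R_j|\le2^{-j-1}\Delta\phi,\qquad y|\nabla R_j|\le2^{-j}.$$
This is possible by (14), because $H_j$ is harmonic and smooth on $\overline{\mathbb D}$. Finally set $\tau_{j+1}=4b_j$.

*The function.* Define $\Psi=\phi-\varepsilon g(\phi)-\sum R_j$ for $t\ge2$, and extend it smoothly to $\mathbb D$. It satisfies the hypotheses of Lemma 3, which gives $f_0$ and $Z$. The series $H=\sum H_j$ converges locally uniformly. Put $f=f_0e^{H+i\tilde H}$. For $t\ge2$,
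$$\log|f|\le\phi-\varepsilon g(\phi)+\sum_j\big(1-\eta(\phi/b_j)\big)H_j. \tag{17}$$

The $j$-th term of the sum is at most $2^{-j}$ unless $2\tau_j\le\phi\le\tau_{j+1}/2$. These ranges are disjoint, and on them $g(\phi)\ge\phi/2$. By (15),
$$\log|f|\le\phi-\tfrac\varepsilon2\,g(\phi)+1 .$$
Thus $f\in\mathcal A^r_s$. In the Bergman case $e^{p\phi}y^{\gamma}=1/y$, and
$$\int_2^\infty e^{-p\varepsilon g(rt)/2}\,dt\le C\sum_je^{-p\varepsilon j/2}<\infty,$$
so $f\in A^p_\gamma$.

The set $E=Z\cup\bigcup_jE^{(j)}$ is separated. On $E_T$, $T\in\mathcal T_j$, the estimates (15)–(17) give $\log|f|\le2\phi+h_T\le-M$. On $Z$ we have $f=0$.

It remains to see that $E$ is a uniqueness set. Define $y_j$ by $\phi(y_j)=\tau_{j+1}$. Every $R_k$ has mean zero on circles centred at the origin. So the mean of $\Psi$ at height $y_j$ is at least $\phi(y_j)-j-2$. Also $y(a)\ge2y_j$ on $E^{(j)}$. By Lemma 3,
$$\sum_{a\in E}(y(a)-y_j)^+\ge\phi(y_j)+\tfrac12j^2-j-C .$$
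By (13), no nonzero function in $X$ vanishes on $E$. Hence $M$ is not a minorant. ∎

## 6. The sharp form of the classical necessary condition

**Proposition 4.** *Every zero set $Z$ for $A^{-\alpha}$ satisfies*
$$\Sigma_Z(F)\le\alpha\kappa(F)+\alpha\log\kappa(F)+C .$$
*The coefficient of $\log\kappa(F)$ cannot be decreased.*

*Proof.* Let $dm$ be normalized length on $\mathbb T$, and put $d(\xi)=\operatorname{dist}(\xi,F)$. Then $\int\log(1/d)\,dm=\kappa(F)+O(1)$.

For probability vectors $(c_b)_{b\in F}$ put $R(\xi)=\sum c_b|\xi-b|^{-2}$, and choose the vector that maximizes $\int\log R\,dm$. Varying towards a point mass and using Fatou's lemma, we get
$$\int\frac{dm(\xi)}{|\xi-b|^2R(\xi)}\le1\qquad(b\in F).$$
For $z$ in the Stolz angle at $b$ we have $|\xi-b|\le C|\xi-z|$. So the Poisson integral of $1/R$ is at most $Cy$ on the star.

Apply Lemma 1 with $\ell=\epsilon/R+\delta$, where $0<\epsilon,\delta\le1$. For the weight $\log(1/y)$, the right side of (8) equals $1$. Hence (4) and (11) give
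$$N_Z(\chi)\le\alpha\int_{y<1}\frac{d\lambda}{y+U}+C .$$

The function $R$ is comparable to $R(\xi)$ within distance $d(\xi)/2$ of $\xi$. So $U\ge c\epsilon/R(\xi)$ on the part $y\le d(\xi)$ of the radius to $\xi$, and
$$\int_0^1\frac{dy}{y+U}\le\log\frac2{d(\xi)}+\log\Big(1+\frac{C\,d(\xi)R(\xi)}\epsilon\Big).$$
The product $d(\xi)R(\xi)$ is at most a constant times the Hardy–Littlewood maximal function of $\sum c_b\delta_b$. By the weak type inequality, $\log(1+d(\xi)R(\xi))$ has bounded integral. Letting $\delta\to0$, we obtain
$$\Sigma_Z(F)\le(1+C\epsilon)\big(\alpha\kappa(F)+\alpha\log(1/\epsilon)+C\big).$$
Take $\epsilon=1/\kappa(F)$.

For sharpness, take integers $1=N_0<N_1<\cdots$ growing so fast that $N_k\ge N_{k-1}^2$, $k=o(\log\log N_k)$, and
$$s_k:=\alpha\log(N_k/N_{k-1})-\log2>0 .$$
Let $f=\prod_{k\ge1}(1-e^{s_k}z^{N_k})$. For $1/N_k\le y\le1/N_{k-1}$,
$$\log|f|\le\alpha\log N_{k-1}+(s_k-N_ky)^++C\le\alpha\log(1/y)+C .$$
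So $f\in A^{-\alpha}$. Let $F_k$ consist of $\lceil CN_k/s_k\rceil$ equally spaced points, with $C$ large. For large $k$, its star contains the zeros of the first $k$ factors, and $\kappa(F_k)=\log N_k-\log\log N_k+O(1)$. Therefore
$$\Sigma_{Z(f)}(F_k)\ge\alpha\log N_k-O(k)=\alpha\kappa(F_k)+(\alpha-o(1))\log\kappa(F_k).\qquad∎$$
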